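\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\RT}{{\rm RT}}
\newcommand{\SSYT}{{\rm SSYT}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}

\title{Webs and canonical bases in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Grassmannians, webs, canonical basis, promotion, positroids}

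\begin{document}
\begin{abstract}
We construct a rotation-invariant basis of SL(k) web invariants for every graded piece of the Grassmannian coordinate ring. It is unitriangular with respect to Lusztig's dual canonical basis, and rotation acts on it by promotion. The construction also gives rotation-invariant web bases for quantum SL(k), for all k. Finally, we determine the pairs (k,d) for which the degree d dual canonical basis consists of web invariants for every Gr(k,n).
\end{abstract}

\maketitle

Let $L_n(d\omega_k)$ be the irreducible polynomial ${\rm GL}_n$-module whose highest weight is the rectangle with $k$ rows and $d$ columns. We identify it with $\CC[\Gr(k,n)]_{(d)}$, the degree $d$ piece of the homogeneous coordinate ring of the Grassmannian. It carries the {\sl dual canonical basis} $\{b_T\}$ of Lusztig and Kashiwara, called the canonical basis below, which is indexed by the semistandard tableaux $T\in\SSYT(d\omega_k,[n])$. The cyclic shift $\chi\colon\Delta_I\mapsto\Delta_{I+1}$ of Pl\"ucker coordinates permutes this basis. One has $\chi(b_T)=b_{\partial T}$, where $\partial$ is {\sl promotion} \cite{Rho}, \cite[Theorem 2.1]{Lam2}.

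The same space is spanned by the invariants $[W]$ of $\SL_k$ {\sl web diagrams}, and $\chi$ acts on these, up to sign, by rotating the diagram. Both $[W]$ and $-[W]$ will be called {\sl web invariants}. Fraser \cite{Fra} proved that every $b_T$ is a web invariant when $d=2$. He asked for a basis of web invariants with the same cyclic symmetry when $d=3$, and perhaps for all~$d$. Our first theorem provides one in every degree.

\begin{maintheorem}\label{thm:basis}
For all $k,d,n$ there is an explicit map $T\mapsto W_T$ from $\SSYT(d\omega_k,[n])$ to $\SL_k$ web diagrams, well defined up to local moves that preserve $[W_T]$, with the following properties.
\begin{enumerate}
\item[(a)] Rotating $W_T$ by one step gives $W_{\partial T}$, up to these moves.
\item[(b)] There is a promotion-invariant partial order $\prec$ such that
$$[W_T]\in\pm b_T+\sum_{S\prec T}\ZZ\, b_S.$$
\end{enumerate}
In particular the $[W_T]$, suitably signed, form a weight basis of $L_n(d\omega_k)$ which $\chi$ permutes according to promotion.
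\end{maintheorem}

Our second theorem says exactly when the lower terms in (b) can be avoided.

\begin{maintheorem}\label{thm:range}
If $d\le2$, or $k\le 2$, or $k=3$ and $d\le5$, then every canonical basis element of $L_n(d\omega_k)$ is an $\SL_k$ web invariant, for every $n$. For every other pair $(k,d)$ and every $n\ge dk$, some canonical basis element is not the invariant of any web.
\end{maintheorem}

The difficulty in Theorem~\ref{thm:basis} comes from tableaux fixed by a power of promotion. A choice of base point on the circle, or of a plabic graph, yields a triangular web basis. But a symmetric tableau needs a symmetric web invariant, and all the choices must respect a single order. We let each tableau choose its own graph:
$$T\ \longrightarrow\ \text{tropical Pl\"ucker vector }p^T\ \longrightarrow\ \text{positroid }\M_T\ \dashrightarrow\ \text{plabic graph}\ \longrightarrow\ \text{web}.$$
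The positroid is the set on which $p^T$ is smallest. We put a graph for it in the middle of the disk, surround this graph by a collar of bridges, and read the edge multiplicities from $p^T$. The dashed arrow involves a choice, which has no effect because $p^T$ is constant in the middle. Triangularity holds because a positroid that contains the Grassmann necklace of another contains all of it.

{\bf Previous work.} Rotation-invariant web bases were known for $k=2$, for $k=3$ by Kuperberg \cite{Kup}, for $k=4$ by Gaetz, Pechenik, Pfannerer, Striker and Swanson \cite{GPPSS1}, and for $d=2$ \cite{Fra,GPPSS2}. The general problem goes back to \cite{Kup} and is recorded as open in \cite{BCG,BER}. Westbury \cite{Wes}, Fontaine \cite{Fon} and Elias \cite{Eli} gave web bases for all $k$, but these depend on a base point.

In Theorem~\ref{thm:range}, the case $d=2$ is Fraser's theorem and the case $k=2$ is in \cite{FK}. The case $k=3$ is essentially due to Khovanov and Kuperberg \cite{KhKu}; see also \cite{HRT}. The new part is the failure for all $k\ge4$ and $d\ge3$. Our example is modeled on the $\SL_4$ benzene web of \cite{GPPSS1}. Banaian, Catania, Gaetz, Moore, Musiker and Wright \cite{BCG} found that, with one exception, the $\SL_3$ web immanants on twelve vertices are among the basis webs of \cite{GPPSS1}. We have to exclude all webs, reduced or not.

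The description of lowest terms in plabic charts by tropical Pl\"ucker vectors follows Rietsch and Williams \cite{RW}. The link between these vectors and positroids is from \cite{SW,ALS}. Early and Lam \cite{EL} relate such vectors in rank three to non-elliptic webs. Our use of square moves to remove a choice extends Fraser's use of flips.

{\bf Cyclic symmetry.} The construction applies to every sequence of fundamental representations, and it survives quantization. Let $V$ be the vector representation. A tableau is {\sl row-strict} if its transpose is semistandard.

\begin{maintheorem}\label{thm:quantum}
Let $\mu\in\{0,\dots,k\}^n$ have sum $dk$. The webs $W(T)$ of Section~\ref{secn:construction}, indexed by the row-strict $k\times d$ tableaux of content $\mu$, give a basis of
$${\rm Hom}_{U_q(\mathfrak{sl}_k)}\Big(\textstyle\bigotimes_{i=1}^n\bigwedge_q^{\mu_i}V,\ \CC(q)\Big).$$
Rotation carries $W(T)$ to $W(\partial T)$, up to moves that preserve the quantum invariant up to sign.
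\end{maintheorem}

Our webs are the output of an algorithm. We do not characterize them by a local condition such as non-ellipticity, and we make no claim about reflections. They need not agree with the known bases as they stand. Remark~\ref{rmk:minimal} gives a non-explicit modification which recovers the bases of Fraser and Kuperberg.

{\bf Duality.} As in \cite{Fra}, we work on a second Grassmannian. Fraser, Lam and Le \cite{FLL} pair $\SL_k$ webs of degree $d$ with $\CC[\Gr(d,n)]_{(k)}$, so that a web extracts one coefficient of a function written in a plabic chart. The web $W(T)$ extracts the lowest coefficient of a canonical basis element. The main outside input is that such an element has a lowest term in every cluster chart \cite{KKKO,KaKi,Qin}.

{\bf Organization.} Section~\ref{secn:construction} defines the webs and shows that the choice involved is harmless. Section~\ref{secn:coefficients} identifies $p^T$ with a lowest term. Section~\ref{secn:triangular} proves triangularity and rotation invariance. Section~\ref{secn:obstruction} contains the dimer argument behind Theorem~\ref{thm:range}. Section~\ref{secn:sszn} passes to semistandard tableaux and proves the three main theorems. We assume $k\ge2$, since $k=1$ is trivial, and we assume familiarity with plabic graphs and positroids \cite{Pos,OPS,Lam1}.

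\section{Tableau-to-web map: row-strict case}\label{secn:construction}

\begin{definition}
An $\SL_k$ {\sl web} is a planar bipartite graph in a disk, with black boundary vertices $1,\dots,n$ in clockwise order, together with edge multiplicities $m_e\in\NN$ that add up to $k$ at each interior vertex. It has {\sl type} $\mu$ if each boundary vertex $i$ meets at most one edge, its {\sl leg}, and the total multiplicity there is $\mu_i$. It is {\sl standard} if $\mu=(1,\dots,1)$.
\end{definition}

A web of type $\mu$ defines an invariant $[W]\in{\rm Hom}_{\SL_k}(\bigotimes_i\bigwedge^{\mu_i}V,\CC)$, with signs as in \cite{FLL}. We use three {\sl moves} and their inverses. The first deletes an edge of multiplicity zero, and the second contracts a bivalent vertex. The third is the {\sl balanced square move}. This is Postnikov's square move at a square whose four multiplicities add up to $k$, with each multiplicity passing to the opposite side. The moves preserve $[W]$ \cite[Section 6]{FLL}, and they preserve the quantum invariant up to sign \cite{CKM,GPPSS2}.

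Fix $\mu$ with $\sum_i\mu_i=dk$. Let $\RT(\mu)$ be the set of row-strict tableaux of content $\mu$ with $k$ rows and $d$ columns. Promotion acts on these through their transposes. If $d=0$ or $d=n$ there is one tableau and an obvious web, so assume $0<d<n$.

\subsection{From tableaux to tropical Pl\"ucker vectors}
We write $K\alpha\beta$ for $K\cup\{\alpha,\beta\}$. A {\sl positive tropical Pl\"ucker vector} is a function $p\colon\binom{[n]}d\to\mathbb{Q}$ such that
\begin{equation}\label{eq:trop}
p_{K\alpha\gamma}+p_{K\beta\delta}=\min(p_{K\alpha\beta}+p_{K\gamma\delta},\ p_{K\alpha\delta}+p_{K\beta\gamma})
\end{equation}
whenever $\alpha,\beta,\gamma,\delta\notin K$ are in cyclic order. The {\sl rectangles cluster} consists of the sets
$$I(a,j)=[a]\cup[j+1,j+d-a],\qquad 0\le a\le d,\quad a\le j\le n-d+a.$$

\begin{lemma}[cf.\ \cite{SW,ALS}]\label{lem:argmin}
Any rational values on the rectangles cluster extend uniquely to a positive tropical Pl\"ucker vector $p$. The set on which $p$ attains its minimum is a positroid.
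\end{lemma}
\begin{proof}
Every Pl\"ucker coordinate is reached from the cluster by three-term exchanges. This gives uniqueness. It also shows that setting $\Delta_I=t^{p_I}$ on the cluster defines totally positive points $X(t)$, $t>0$. As $t\to0$ we have $\Delta_J(X(t))\sim c_Jt^{p_J}$ with $c_J>0$, and the exponents satisfy \eqref{eq:trop}. The limit of $X(t)$ is a totally nonnegative point whose nonzero Pl\"ucker coordinates are those of minimal exponent.
\end{proof}

{\bf Construction.} For $T\in\RT(\mu)$, let $c_T(a,j)$ be the number of entries of $T$ that are at most $j$ and lie outside the first $a$ columns. Let $p^T$ be the positive tropical Pl\"ucker vector with
\begin{equation}\label{eq:pT}
p^T_{I(a,j)}=c_T(a,j)-\tfrac kn(j-a)(d-a)+{\rm const}.
\end{equation}
The constant is chosen so that the values on the $n$ cyclic intervals add up to zero. It depends only on $\mu$, and it vanishes if $T$ is standard. Let $\M_T$ be the positroid on which $p^T$ is minimal.

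\begin{example}\label{eg:running}
Let $k=4$, $d=2$, and let $T$ have rows $12$, $34$, $56$, $78$. Then $p^T_{ij}$ is $\frac12$ if $i,j$ are both odd, $-\frac12$ if both are even, and $0$ otherwise. So $\M_T=\binom{\{2,4,6,8\}}2$.
\end{example}

\subsection{From positroids to plabic graphs}
Plabic graphs are bipartite with black boundary vertices. Trips turn left at white vertices and right at black ones. The label of a face contains $i$ if the face is to the left of the trip ending at $i$. We write $\F(G)$ for the set of face labels of a reduced graph $G$. If $G$ represents the positroid $\M$, then $\F(G)\subset\M$, and the boundary faces carry the Grassmann necklace of $\M$ \cite{OPS}. A {\sl top-cell graph} is a reduced graph for $\binom{[n]}d$.

\begin{lemma}\label{lem:necklace}
If a positroid $\M'$ contains the Grassmann necklace of a positroid $\M$, then $\M'\supset\M$.
\end{lemma}
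\begin{proof}
The necklace element $I_a(\M)$ is the least member of $\M$ in the cyclically shifted Gale order $\le_a$. Hence $I_a(\M')\le_aI_a(\M)\le_aJ$ for all $a$ and all $J\in\M$. By Oh's theorem \cite{Oh}, $\M'$ consists of the $J$ with $I_a(\M')\le_aJ$ for all $a$.
\end{proof}

{\bf Construction.} Let $\M$ be a positroid with bounded affine permutation $\pi$. Choose a reduced graph $G_0$ for $\M$, the {\sl core}. Call $i\in\ZZ/n$ a descent if $\pi(i)>\pi(i+1)$. Not every $i$ is a descent, because $\pi(i+n)=\pi(i)+n$. At each descent $i$ such that $i-1$ is not a descent, add a bridge from a white vertex on leg $i$ to a black vertex on leg $i+1$. These bridges use disjoint pairs of legs. Each one exchanges $\pi(i)$ and $\pi(i+1)$, leaving a bounded affine permutation with one fewer inversion. Repeat until no descent remains.

\medskip
Adding a bridge at a descent keeps the graph reduced, with the usual conventions for lollipops and bivalent vertices \cite[Section 7]{Lam1}. So the result $G$ is a top-cell graph. A bridge reroutes two trips near their sources. The old faces therefore keep their labels, and the one new face is labeled by the new necklace element $I_{i+1}$. Thus
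\begin{equation}\label{eq:faces}
\F(G)=\F(G_0)\sqcup\A(\M),
\end{equation}
where the {\sl collar} $\A(\M)$ depends only on $\M$. The rule for adding bridges commutes with rotation.

\subsection{From plabic graphs to web diagrams}
Let $G$ be a top-cell graph and $h\colon\F(G)\to\mathbb{Q}$ a function. Traverse an edge $e$ from black to white, and let $K\ell$ and $Kr$ be the faces on its left and right. Set
\begin{equation}\label{eq:mult}
m_e(h)=\tfrac kn\,\overline{\ell-r}+h_{K\ell}-h_{Kr},
\end{equation}
where $\overline{\ell-r}\in[1,n-1]$ is the residue modulo $n$. Read clockwise, the labels around a white vertex are $K\cup\{a_1\},\dots,K\cup\{a_t\}$, and those around a black vertex are $L\setminus\{a_1\},\dots,L\setminus\{a_t\}$, with the $a_i$ in cyclic order \cite{OPS}. So the residues at an interior vertex add up to $n$, and the $m_e(h)$ add up to~$k$.

Conversely, the multiplicities of a web on $G$ differ from $m(0)$ by a divergence-free flow, so they have the form $m(h)$. We call $h$ the {\sl height function} of the web and normalize it to have sum zero on the boundary faces. Its boundary values then depend only on the type.

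Suppose that $K\alpha\gamma$ is a square face, with neighbors $K\alpha\beta$, $K\beta\gamma$, $K\gamma\delta$, $K\alpha\delta$. By \eqref{eq:mult}, its four multiplicities add up to $k+s$, where
\begin{equation}\label{eq:defect}
s=h_{K\alpha\delta}+h_{K\beta\gamma}-h_{K\alpha\beta}-h_{K\gamma\delta}.
\end{equation}
Let $G'$ be the result of the square move. Let $h'$ agree with $h$ on the common faces, and put
\begin{equation}\label{eq:hprime}
h'_{K\beta\delta}=h_{K\alpha\beta}+h_{K\gamma\delta}-h_{K\alpha\gamma}.
\end{equation}
Number the sides of the square so that raising $h_{K\alpha\gamma}$ increases $m_1$ and $m_3$. Then \eqref{eq:mult} shows that the sides of the new square opposite to sides $1,2,3,4$ have multiplicities
\begin{equation}\label{eq:newmult}
m_1,\quad m_2-s,\quad m_3,\quad m_4-s.
\end{equation}

{\bf Summary.} Given $T\in\RT(\mu)$, build $G$ from the positroid $\M_T$. The web $W(T)$ is the graph $G$ with multiplicities $m(p^T)$.

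\medskip
Proposition~\ref{prop:lowest} will show that $m(p^T)$ is a web of type $\mu$ on every top-cell graph. In particular these multiplicities are nonnegative integers.

\begin{proposition}\label{prop:core}
Up to moves, $W(T)$ does not depend on the choice of core.
\end{proposition}
\begin{proof}
Two cores are connected by square moves and by contracting or inserting bivalent vertices \cite[Theorem 13.4]{Pos}. The latter operations respect \eqref{eq:mult}. All six labels involved in a square move of the core lie in $\M_T$, where $p^T$ is constant. So $s=0$, and $p^T$ satisfies \eqref{eq:hprime}. By \eqref{eq:newmult}, the move is a balanced square move of webs.
\end{proof}

\begin{example}
In Example~\ref{eg:running}, the core is a square attached to the legs $2,4,6,8$. Its sides get multiplicity $1$. The first round of bridges creates forks at $\{2,3\}$, $\{4,5\}$, $\{6,7\}$ and $\{8,1\}$. The bridges of the second round get multiplicity $0$. The outcome is Fraser's web for $T$. Here $\partial^2T=T$, and rotation by two steps exchanges the two possible cores.
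\end{example}

\section{Webs as coefficients}\label{secn:coefficients}
Let $R_\mu$ be the weight $\mu$ subspace of $\CC[\Gr(d,n)]_{(k)}$. For $T\in\RT(\mu)$, let $f_T\in R_\mu$ be the canonical basis element indexed by the transpose of $T$.

A {\sl dimer cover} of a web or plabic graph $G$ is a set of edges that covers each interior vertex once. Its {\sl boundary} is the set of boundary vertices it uses. Give each edge a variable $x_e$. Replacing $\Delta_I$ by the generating function of the covers with boundary $I$ turns $f\in R_\mu$ into a well-defined polynomial $f^G$. By \cite[Theorem 4.8 and (5.16)]{FLL}, there is a perfect pairing between the invariants of type $\mu$ and $R_\mu$ such that, for a web $W$ with graph $G$ and multiplicities $m$,
\begin{equation}\label{eq:pairing}
\langle[W],f\rangle=\text{the coefficient of $\textstyle\prod_ex_e^{m_e}$ in $f^G$}.
\end{equation}
In particular, $\langle[W],\Delta_{I_1}\cdots\Delta_{I_k}\rangle$ counts the decompositions of $W$ into an ordered sum of $k$ dimer covers with boundaries $I_1,\dots,I_k$.

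We quote the following consequence of monoidal categorification.

\begin{theorem}[\cite{KKKO}, {\cite[Section 3]{KaKi}}; see also \cite{Qin}]\label{thm:pointed}
The canonical basis of $\CC[\Gr(d,n)]$ contains the cluster monomials. In any seed, with extended cluster $z$ and exchange ratios $\hat y$, each basis element $f$ has the form $z^g\Phi(\hat y)$, where $\Phi$ is a polynomial with coefficients in $\NN$ and constant term $1$. The leading term $z^g$ determines $f$. After mutation at $r$, the new leading term of $f$ is the new leading term of $z^g(1+\hat y_r)^{\max(-g_r,0)}$. The same statements hold with all exchange ratios inverted.
\end{theorem}

The mutation rule here is the usual tropical transformation of $g$-vectors. The sources treat unipotent coordinate rings. The Grassmannian reduces to that case when one frozen variable is set to $1$ \cite[Section 10]{GLS}.

For a height function $h$ on a top-cell graph, write $x^h=\prod_ex_e^{m_e(h)}$.

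\begin{proposition}\label{prop:lowest}
Let $G$ be a top-cell graph and $T\in\RT(\mu)$. Then
$$f_T^G=x^{p^T}+\sum_hc_hx^h,\qquad c_h\in\NN,$$
where the sum is over height functions with $h\ge p^T$ and $h\ne p^T$ on $\F(G)$. Distinct tableaux in $\RT(\mu)$ give distinct restrictions of $p^T$ to $\F(G)$.
\end{proposition}
\begin{proof}
{\sl Step 1: there is a lowest term.} Every monomial of $f_T^G$ is a web of type $\mu$ on $G$. By \cite[Theorem 1.1]{MaSc} and \cite{MuSp}, the twist of $f_T$ has a Laurent expansion in the seed of $G$ obtained from $f_T^G$ by an injective substitution of monomials; see also \cite[Section 3]{BCG}. Up to a frozen factor independent of $m$, the substitution is
$$\prod_ex_e^{m_e}\ \longmapsto\ \prod_{I\in\F(G)}\Delta_I^{\,k\gamma_I-\sum_{e\text{ on }I}m_e}.$$
Here $\gamma_I$ depends only on $G$ and equals $r-1$ for an interior face with $2r$ sides. Raising the height of an interior face $I$ by one therefore multiplies the image by $\hat y_I^{\pm1}$, with the same sign for all $G$ and $I$.

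The twist is a quasi-cluster automorphism \cite{MaSc,CLSW,Pre}: it permutes the seeds up to frozen factors and preserves exchange ratios. So the assertions of Theorem~\ref{thm:pointed} about leading terms also hold for the twists of basis elements. Take the version that matches the sign above. It shows that $f_T^G$ has coefficients in $\NN$, and has a term $x^h$ with coefficient $1$ that lies below all other terms. This {\sl lowest term} determines $T$.

{\sl Step 2: square moves.} Keep the notation of \eqref{eq:defect}--\eqref{eq:newmult}. Let $x_1,\dots,x_4$ be the variables on the square, and let $y=x_1x_3/(x_2x_4)$ be the monomial that raises $h_{K\alpha\gamma}$. The square move passes each weight to the opposite side and divides it by $E=x_1x_3+x_2x_4$. It also divides each Pl\"ucker coordinate by $E$. So a monomial of $G'$ corresponds to $E^k$ times its expression in the old weights. By \eqref{eq:newmult}, this gives
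$$x'^{\,h'}=x^h\,E^s(x_2x_4)^{-s}=x^h(1+y)^s,\qquad y'=y^{-1},$$
where $y'$ raises the height of $K\beta\delta$.

Let $x^h$ be the lowest term of $f_T^G$. Under the substitution of Step 1, the exponent of $\Delta_{K\alpha\gamma}$ is $k-(k+s)=-s$. By the mutation rule, the lowest term of $f_T^{G'}$ is that of
$$x^h(1+y)^{\max(s,0)}=x'^{\,h'}(1+y'^{-1})^{\max(-s,0)}.$$
Its height is $h'_{K\beta\delta}+\min(s,0)$ at the new face and is unchanged elsewhere. This is the relation \eqref{eq:trop}. All top-cell graphs are move equivalent, so the lowest terms on all of them are restrictions of one positive tropical Pl\"ucker vector.

{\sl Step 3: this vector is $p^T$.} It suffices to check this on the graph $G_\square$ of the rectangles cluster. We first find the lowest dimer cover with a given boundary $J$; the answer is also contained in \cite{RW}. Regard a cover as a web with $k=1$. Put $\tilde h_I=h_I+\frac1n\sum_{i\in I}i$, shifted so that it vanishes at $[d]$. In \eqref{eq:mult}, the multiplicity is $\tilde h_{K\ell}-\tilde h_{Kr}$ if $\ell>r$, and one more than this if $\ell<r$. Hence
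$$\eta_I=\max_{0\le i\le n}\big(|J\cap[i]|-|I\cap[i]|\big)$$
is the function $\tilde h$ of a cover with boundary $J$, and $\eta_{I(a,j)}=\max(|J\cap[j]|-a,0)$. The faces $I(a,j)$ and $I(a+1,j)$ share a vertex, so every cover satisfies
$$0\le\tilde h_{I(a,j)}-\tilde h_{I(a+1,j)}\le1.$$
For fixed $j$, the two extreme values of $a$ give boundary faces, where $\tilde h=\eta$. It follows that $\tilde h\ge\eta$. Now add over the rows $J$ of $T$ and compare with \eqref{eq:pT}. We see that the standard monomial $\Delta_T=\prod_J\Delta_J$ has lowest term $x^{p^T}$ on $G_\square$.

For $j\le n$ and a partition $\nu$, consider the sum of the ${\rm GL}_j$-isotypic components of $\CC[\Gr(d,n)]_{(k)}$ whose highest weights are dominated by $\nu$. It is spanned by the $\Delta_S$ such that the entries $\le j$ of the transpose of $S$ fill a shape dominated by $\nu$ \cite{DEP}. It is also spanned by the corresponding $f_S$ \cite[27.1.8]{Lus}. Intersecting over $j$, the $f_S$ with $p^S\ge p^T$ on $\F(G_\square)$ span the same space as the corresponding $\Delta_S$. This holds for all $T$, and the numbers $c_T(a,j)$ determine $T$. So $f_T$ is a nonzero multiple of $\Delta_T$ plus standard monomials with higher lowest terms. Its lowest term is therefore $x^{p^T}$.
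\end{proof}

\section{Triangularity and duality}\label{secn:triangular}

\begin{definition}
For $T\in\RT(\mu)$, set
$$\kappa(T)=\Big(\min p^T,\ \ -|\M_T|,\ \ \sum_{I\in\A(\M_T)}p^T_I\Big).$$
For $S,T\in\RT(\mu)$, write $S\prec T$ if $\kappa(S)$ is lexicographically smaller than $\kappa(T)$.
\end{definition}

The following theorem is the center of the paper.

\begin{theorem}\label{thm:triangular}
Let $S,T\in\RT(\mu)$.
\begin{enumerate}
\item[(a)] The rotation of $W(T)$ is $W(\partial T)$ up to moves, and $\kappa(\partial T)=\kappa(T)$.
\item[(b)] The number $\langle[W(T)],f_S\rangle$ lies in $\NN$. It equals $1$ if $S=T$, and otherwise it vanishes unless $S\prec T$.
\end{enumerate}
In particular the $[W(T)]$ form a basis of the invariants of type $\mu$.
\end{theorem}
\begin{proof}
(a) We have $\chi(f_T)=f_{\partial T}$. So rotating a top-cell graph $G$ turns $f_T^G$ into the expansion of $f_{\partial T}$ on the rotated graph. Formula \eqref{eq:mult} and the normalization of heights commute with rotation. Every $d$-subset labels a face of some top-cell graph, so Proposition~\ref{prop:lowest} gives $p^{\partial T}_{I+1}=p^T_I$ for all $I$. Hence $\M_{\partial T}$ and its collar are the rotations of $\M_T$ and its collar, and $\kappa(\partial T)=\kappa(T)$. The rotation of $W(T)$ is the web of $\partial T$ built on the rotated core. Now apply Proposition~\ref{prop:core}.

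(b) Let $G$ be the graph of $W(T)$ and $G_0$ its core. By \eqref{eq:pairing}, the pairing is the coefficient of $x^{p^T}$ in $f_S^G$. By Proposition~\ref{prop:lowest}, it lies in $\NN$ and equals $1$ for $S=T$. Suppose that it is nonzero and $S\ne T$. Then
\begin{equation}\label{eq:below}
p^S\le p^T\text{ on }\F(G),\text{ with strict inequality at some face.}
\end{equation}
On $\F(G_0)$ the function $p^T$ takes its minimum value, so $\min p^S\le\min p^T$. If this is strict, then $S\prec T$.

Suppose that the minima agree. Then \eqref{eq:below} forces $\F(G_0)\subset\M_S$. So $\M_S$ contains the necklace of $\M_T$, and $\M_S\supset\M_T$ by Lemma~\ref{lem:necklace}. If this inclusion is strict, then $S\prec T$.

Finally suppose that $\M_S=\M_T$ as well. Then the collars agree, and $p^S=p^T$ on $\F(G_0)$. By \eqref{eq:faces}, the strict inequality in \eqref{eq:below} occurs in the collar. So the third coordinate of $\kappa(S)$ is the smaller one, and again $S\prec T$.
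\end{proof}

When $n=dk$, the invariants of standard type form the multilinear part of $\CC[\Gr(k,n)]_{(d)}$. The next lemma is a form of Kazhdan--Lusztig duality. It was anticipated in \cite{FLL,Fra}, and we include the argument.

\begin{lemma}\label{lem:dual}
For standard tableaux $S,T$ we have $\langle b_S,f_T\rangle=\pm\delta_{S,T}$.
\end{lemma}
\begin{proof}
Up to signs, $\{b_S\}$ and $\{f_T\}$ are the Kazhdan--Lusztig bases of the cell modules of $\mathfrak{S}_n$ for two conjugate rectangles \cite{Bru,Ska,Rho}. Right multiplication by $w_0$ complements left descent sets and transposes insertion tableaux. It preserves the edge weights of the $W$-graph \cite[Corollary 3.2]{KL}. So there is an equivariant pairing of the two modules into the sign representation for which the bases are dual up to signs. The pairing $\langle\,,\rangle$ has the same equivariance \cite[Theorem 8.1]{FLL}. By Schur's lemma, $\langle b_S,f_T\rangle=\pm c\,\delta_{S,T}$ for a constant $c$.

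The basis element $\Delta_{[1,k]}\Delta_{[k+1,2k]}\cdots$ is the invariant of a union of claws. Its pairings with Pl\"ucker monomials are integers and include the value $1$. These monomials span the same lattice as the $f_T$, so $c=\pm1$.
\end{proof}

Recall that an $\SL_3$ web is {\sl non-elliptic} if, in trivalent form, it has no closed component and no interior face with fewer than six sides. These webs form Kuperberg's basis.

\begin{lemma}\label{lem:sl3}
For $k=3$, the invariant $[W]$ of any web is an $\NN$-combination of invariants of non-elliptic webs, and each of these pairs into $\NN$ with every $f_S$.
\end{lemma}
\begin{proof}
In the conventions of \cite{FLL}, Kuperberg's loop, bigon and square relations have coefficients in $\NN$. A non-elliptic web has no bigon and admits no square move, so it is a reduced plabic graph (cf.\ \cite{HR}). Bridges of multiplicity zero extend it to a top-cell graph, and Proposition~\ref{prop:lowest} applies.
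\end{proof}

\begin{remark}\label{rmk:minimal}
The basis can be made minimal, at the cost of further choices. Regard invariants as functionals on $R_\mu$. Consider the web invariants $w$ that are fixed by every rotation fixing $T$ and satisfy
$$\langle w,f_T\rangle=1,\qquad 0\le\langle w,f_S\rangle\le\langle[W(T)],f_S\rangle\ \text{ for all }S.$$
They form a finite set containing $[W(T)]$. Choose a coefficientwise minimal one for one tableau in each promotion orbit, and rotate it. This gives another rotation-invariant basis satisfying Theorem~\ref{thm:triangular}(b).

If the vector dual to $f_T$ is a web invariant, then it is the only minimal choice. So the modified basis contains every standard $b_T$ that is a web invariant, up to sign, and it is Fraser's basis when $d=2$. If $k=3$, Lemma~\ref{lem:sl3} shows that exactly one non-elliptic summand of $w$ pairs nontrivially with $f_T$. By uniqueness that summand has the required symmetry, so it equals $w$ when $w$ is minimal. Thus the modified basis is Kuperberg's.
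\end{remark}

\section{An obstruction in degree three}\label{secn:obstruction}
Let $k\ge4$. Consider the following six monomials on $\Gr(3,6)$, all of weight $(k-1,1,k-1,1,k-1,1)$:
\begin{align*}
u_0&=\Delta_{135}^{k-3}\Delta_{123}\Delta_{345}\Delta_{156}, & u_3&=\Delta_{135}^{k-2}\Delta_{126}\Delta_{345},\\
u_1&=\Delta_{135}^{k-3}\Delta_{125}\Delta_{134}\Delta_{356}, & u_4&=\Delta_{135}^{k-2}\Delta_{234}\Delta_{156},\\
u_2&=\Delta_{135}^{k-3}\Delta_{235}\Delta_{145}\Delta_{136}, & u_5&=\Delta_{135}^{k-2}\Delta_{456}\Delta_{123}.
\end{align*}

\begin{proposition}\label{prop:obstruction}
Let $W$ be any $\SL_k$ web of this type. If $\langle[W],u_0\rangle\ne0$, then $\langle[W],u_i\rangle\ne0$ for some $i\in\{1,\dots,5\}$.
\end{proposition}
\begin{proof}
We are given a decomposition of $W$ into dimer covers with boundaries $123$, $345$, $156$ and $k-3\ge1$ copies of $135$. We must rearrange it into a decomposition belonging to another $u_i$.

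Fix one cover $D_0$ with boundary $135$. Each cover $D$ has an integer height function $h_D$ on the faces, unique up to a constant. Its jump from the right of $e$ to the left of $e$ is $1_D(e)-1_{D_0}(e)$, where edges are directed from black to white. Conversely, an integer function comes from a cover if and only if its jump across each $e$ is at least $-1_{D_0}(e)$. So pointwise maxima and minima of height functions are height functions. Sorting the heights of several covers pointwise thus yields new covers with the same sum.

Let $F_i$ be the boundary face between $i$ and $i+1$. Normalize the heights of the covers with boundaries $123$, $345$, $156$ to take the values $0$ and $1$ on the boundary faces. They equal $1$ on $\{F_2,F_3,F_4\}$, $\{F_4,F_5,F_6\}$ and $\{F_6,F_1,F_2\}$ respectively. Sort them. The maximum and the minimum are constant on the boundary, so they have boundary $135$. The median is a cover $D$ with boundary $246$, and $h_D$ is $1$ on the even faces and $0$ on the odd ones.

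There are now at least three covers with boundary $135$. Normalize their heights to vanish on the boundary, and sort three of them to obtain $A,B,C$ with $h_A\ge h_B\ge h_C$.

The symmetric difference of $D$ and $B$ consists of cycles and of three disjoint paths, which match the six boundary vertices without crossings. We may exchange the two covers along any of these paths. The function $h_D-h_B$ is constant on the faces along either side of such a path, because the edges separating consecutive faces lie in neither cover. The same remarks apply with $A$ or $C$ in place of $B$. There are three cases.

{\sl Some path joins opposite vertices.} Exchanging along it gives a decomposition belonging to $u_3$, $u_4$ or $u_5$.

{\sl The paths join $23$, $45$, $61$.} Let $P$ be the path from $2$ to $3$, and $U$ the closed region containing $F_2$ that it cuts off. The faces along the outer side of $P$ have $h_D-h_B=0$. Let $Q$ be the path of $D$ and $A$ that starts at $2$. The faces along the $F_2$ side of $Q$ have $h_D-h_A=1$, and hence $h_D-h_B\ge1$. This chain of successively adjacent faces starts in $U$ and cannot cross $P$. So $Q\subset U$. Thus $Q$ ends at $3$ and is disjoint from the path of $D$ and $B$ that joins $4$ to $5$. Exchange along both paths. The new boundaries of $A,B,D$ are $125$, $134$, $356$, which gives $u_1$.

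{\sl The paths join $12$, $34$, $56$.} Let $P$ be the path from $1$ to $2$, and $U$ the closed region containing $F_1$ that it cuts off. The faces along the outer side of $P$ have $h_D-h_B=1$. Let $Q$ be the path of $D$ and $C$ that starts at $2$. The faces along its $F_1$ side have $h_D-h_C=0$, and hence $h_D-h_B\le0$. As before $Q\subset U$, so $Q$ ends at $1$ and avoids the path joining $3$ to $4$. Exchange along both. The new boundaries of $C,B,D$ are $235$, $145$, $136$, which gives $u_2$.
\end{proof}

\section{Semistandardization}\label{secn:sszn}
Let $\lambda\in\NN^n$ have sum $dk$. Given a multilinear invariant of $dk$ vectors, we may substitute $\lambda_1$ copies of $v_1$, then $\lambda_2$ copies of $v_2$, and so on. This defines a map $\sigma_\lambda$ onto the weight $\lambda$ subspace of $L_n(d\omega_k)$. For a semistandard tableau $T$ of content $\lambda$, let $\hat T$ be its standardization, in which equal entries are numbered from left to right. By \cite{Bru,Ska,Rho},
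\begin{equation}\label{eq:specialize}
\sigma_\lambda(b_{\hat T})=b_T,\qquad\sigma_\lambda(b_S)=0\ \text{ if $S$ is not of the form $\hat T$.}
\end{equation}

\begin{definition}
The web $W_T$ is obtained from the standard web $W(\hat T)$ by attaching its first $\lambda_1$ legs to boundary vertex $1$, its next $\lambda_2$ legs to boundary vertex $2$, and so on. As in \cite{Fra}, its invariant is $[W_T]=\sigma_\lambda[W(\hat T)]$. We write $S\prec T$ if $S$ and $T$ have the same content and $\hat S\prec\hat T$.
\end{definition}

We can now prove the main theorems.

\begin{proof}[Proof of Theorem~\ref{thm:basis}]
For standard tableaux, combine Proposition~\ref{prop:core}, Theorem~\ref{thm:triangular} and Lemma~\ref{lem:dual}. For general $T$, applying $\sigma_\lambda$ and using \eqref{eq:specialize} gives (b). The standardization of $\partial T$ is $\partial^{\lambda_n}\hat T$, and rotating $W_T$ by one step rotates $W(\hat T)$ by $\lambda_n$ steps. So Theorem~\ref{thm:triangular}(a) gives (a) and the invariance of $\prec$. Finally, sign each $[W_T]$ so that $b_T$ has coefficient $+1$. Since $\chi(b_T)=b_{\partial T}$, the signed invariants are permuted by $\chi$.
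\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:range}]
By \eqref{eq:specialize}, the positive assertions need only be checked for standard tableaux. For the negative ones it suffices to find a standard counterexample with $n=dk$, since it remains a counterexample when unused vectors are added. The case $d=1$ is trivial, the case $d=2$ is \cite{Fra}, and the case $k=2$ is \cite{FK}.

{\sl The case $k\ge4$, $d\ge3$.} Let $\mu=(k-1,1,k-1,1,k-1,1,k,\dots,k)$, with $d+3$ entries. Adjoin $7,\dots,d+3$ to every index set in $u_0,\dots,u_5$. This gives six distinct elements $\tilde u_i\in R_\mu$. Each is a product of pairwise weakly separated Pl\"ucker coordinates. It is therefore a cluster monomial \cite{OPS}, and a canonical basis element by Theorem~\ref{thm:pointed}.

Apply \eqref{eq:specialize} to $\Gr(d,dk)$. There is a unique standard $T$ with $\sigma_\mu(f_T)=\tilde u_0$. By Lemma~\ref{lem:dual}, $\pm\langle b_T,f\rangle$ is the coefficient of $\tilde u_0$ in the canonical basis expansion of $\sigma_\mu(f)$.

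Suppose that $[W]=c\,b_T$ for a standard web $W$ and some $c\ne0$. For each $i$, join the $i$th block of $\mu_i$ legs of $W$ to a new black vertex. Join that vertex, with multiplicity $k-\mu_i$, to a new white vertex carrying a leg of multiplicity $\mu_i$. Call the result $W'$. A decomposition of $W'$ with boundaries $I_1,\dots,I_k$ amounts to a decomposition of $W$ whose boundaries lift them. There are $\prod_i\mu_i!$ lifts, and $\sigma_\mu$ sends the Pl\"ucker monomial of each lift to $\Delta_{I_1}\cdots\Delta_{I_k}$. So pairing with $[W']$ is $\pm c\prod_i\mu_i!$ times the coefficient of $\tilde u_0$. It is nonzero on $\tilde u_0$ and vanishes on the other five monomials. The legs of multiplicity $k$ lie in every cover and can be deleted along with their white vertices. This contradicts Proposition~\ref{prop:obstruction}.

{\sl The case $k=3$.} Khovanov and Kuperberg \cite{KhKu} showed that, for at most twelve tensor factors $V$ or $V^*$, the non-elliptic webs are the canonical invariants, with one exception up to rotation. The exception has six factors of each kind, and it differs from a canonical invariant by another non-elliptic web. We also use two injective maps that send canonical invariants to canonical invariants, up to sign \cite[Chapter 27]{Lus}, \cite{KhKu}. The first splits a factor $V^*=\bigwedge^2V$ into two adjacent factors $V$. The second inserts a determinant on three new adjacent factors. On webs they attach a fork and a tripod. Their images are the invariants antisymmetric in the new factors.

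The theorem of \cite{KhKu} settles $d\le4$ directly. Let $d=5$. Call $i\in\ZZ/15$ a fork of $b_T$ if $b_T$ is antisymmetric in $v_i$ and $v_{i+1}$. Every descent of $T$ is a fork, and $T$ has at least two descents. Apply this to a cyclic shift of $b_T$ that has a fork at $15$, to see that $b_T$ has at least three forks. If two forks are adjacent, then up to rotation $b_T$ comes from a canonical invariant of twelve factors $V$ by inserting a determinant. Otherwise it comes by splitting from a canonical invariant of twelve factors, only three of which are $V^*$. The exception arises in neither case, so $b_T$ is a web invariant.

Let $d\ge6$. By Lemmas~\ref{lem:dual} and~\ref{lem:sl3}, a standard $b_T$ that is a web invariant is, up to sign, the invariant of a single non-elliptic web. If this held for all $T$, the two bases would agree up to signs. But splitting the six factors $V^*$ of the exceptional web and inserting $d-6$ tripods gives a standard non-elliptic web that is not canonical.
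\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quantum}]
The quantum invariant of a web has coordinates in $\ZZ[q,q^{-1}]$ and specializes at $q=1$ to the classical invariant, up to sign \cite{CKM}. By Theorem~\ref{thm:triangular}, the quantum invariants of the $W(T)$ are therefore linearly independent. The classical and quantum invariant spaces have the same dimension, so they form a basis. The assertion about rotation is Theorem~\ref{thm:triangular}(a), because the moves hold at generic $q$.
\end{proof}

\end{document}
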